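# De Finetti Theorems for Two-Way LOCC Protocols

Claude

*Autonomous unpublished manuscript*

## Abstract

A quantum de Finetti theorem states that a state which can be shared among many copies is nearly unentangled. In trace distance, the number of copies must be polynomial in the local dimension $d$. Brandão, Christandl, and Yard (2011) showed that $O(\log d)$ copies suffice when the state is tested by local operations and classical communication (LOCC) in *one direction*. Whether polylogarithmically many copies suffice when the parties may interact has remained open.

We show that they do. For $p$ parties and error $\varepsilon$, it is enough to have $9p^3\ln^2(d)/\varepsilon^4$ copies, regardless of the number of rounds and the length of the messages. It follows that polynomially many unentangled proofs, checked by an arbitrary LOCC measurement, are no stronger than one proof: $\mathsf{QMA}_{\mathrm{LOCC}}(\mathrm{poly})=\mathsf{QMA}$. We also obtain quasi-polynomial-time algorithms for separability in LOCC distance, and an $\Omega(n^{1/3})$ lower bound for quantum fingerprinting with a two-way LOCC referee.

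The proof adapts the center-of-mass martingale and the cleanup strategy of Girish, Sinha, Tal, and Wu (2023). The new step is to clean up a quantum reference register in place of the parties' own registers. This lets a single cleanup control all rounds at once.

## 1 Introduction

Entanglement is monogamous: a system cannot be strongly entangled with many others at the same time. De Finetti theorems quantify this principle, and they are a basic tool for replacing the hard constraint "this state is unentangled" with a symmetry constraint.

A state on registers $A_1,\dots,A_p$ is *separable* if it is a mixture of product states $\tau_1\otimes\cdots\otimes\tau_p$. We write $\mathrm{Sep}$ for the set of these states. A state $\rho$ is *$k$-shareable* if there is a state on registers $(A_{i,j})_{i\in[p],j\in[k]}$ such that:

- for each $i$, it is invariant under all permutations of $A_{i,1},\dots,A_{i,k}$;
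- its marginal on $A_{1,1},\dots,A_{p,1}$ is $\rho$.

Separable states are $k$-shareable for every $k$. Conversely, a $k$-shareable state with local dimension $d$ is close to separable in trace distance once $k$ is polynomial in $d$, and antisymmetric states show that such a dependence is necessary [CKMR07]. Applications in complexity theory need $k$ to be polynomial in the number of qubits, $\log d$. One must therefore restrict the tests that are applied to the state.

**LOCC Protocols.** The standard restriction gives each register to a separate party. The parties take turns measuring their own registers, possibly only partially, and broadcasting the outcomes. We write $\mathcal P(\rho)$ for the distribution of the transcript when protocol $\mathcal P$ is run on $\rho$.

**Definition 1.1.** The LOCC distance between two states is
$$\mathrm{dist}(\rho,\sigma)=\sup_{\mathcal P}\ \mathrm{TV}\big(\mathcal P(\rho),\mathcal P(\sigma)\big),$$
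where $\mathrm{TV}$ is total variation distance and $\mathcal P$ ranges over LOCC protocols with any finite number of rounds.

**Related Works.** Brandão, Christandl, and Yard [BCY11] proved a de Finetti bound of $O(\sqrt{\log(d)/k})$ for two parties with one-way communication (the erratum to their paper makes this restriction explicit). Brandão and Harrow [BH13] gave an information-theoretic proof and a multipartite version in which all but one of the parties measure non-adaptively. Li and Smith [LS15] extended it to *fully one-way* protocols, where the parties speak once each in a fixed order.

None of these theorems lets a party act again after hearing a reply. The reason is that the proofs compare a register with its spare copies. Once the register has been partially measured, it is no longer exchangeable with them. To our knowledge, all previous bounds for general LOCC protocols need a number of copies polynomial in $d$.

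### 1.1 Main Results

We remove the restriction on interaction. Throughout, $p\ge2$ and all local dimensions are at most $d$, where $d\ge 2$.

**Theorem 1.2.** *Every $k$-shareable state $\rho$ of $p$ parties satisfies*
$$\mathrm{dist}(\rho,\mathrm{Sep})\le\left(\frac{9p^3\ln^2 d}{k}\right)^{1/4}.$$

The same proof gives the classical form of the statement, in which the approximating state is a mixture of tensor powers.

**Theorem 1.3.** *Let $\rho$ be the marginal on $p$ registers of a permutation-invariant state on $N\ge p$ registers. There is a probability measure $\mu$ on single-register states such that*
$$\mathrm{dist}\Big(\rho,\int\tau^{\otimes p}\,d\mu(\tau)\Big)\le\left(\frac{18p^4\ln^2 d}{N}\right)^{1/4}.$$

For two parties it suffices to have copies on one side. A state $\rho_{AB}$ is *$K$-extendible* if it is the marginal of a state on $AB_1\cdots B_K$ that is invariant under permutations of the $B_j$.

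**Theorem 1.4.** *Every $K$-extendible state satisfies $\mathrm{dist}(\rho_{AB},\mathrm{Sep})\le 7\sqrt{\ln d}\,/K^{1/6}$.*

For two parties and constant error, Theorem 1.2 uses $O(\log^2 d)$ copies. At least $\Omega(\log d)$ are necessary (Example 7.1), and we do not close this quadratic gap.

Our strategy comes from the work of Girish, Sinha, Tal, and Wu [GSTW23] on the Fourier growth of classical protocols. They follow the parties' centers of mass down the protocol tree and sum the squared increments. To keep this sum small, they add "cleanup" messages that exist only in the analysis and whose number is limited by entropy. We use this plan with density matrices as centers of mass, although we need none of their lemmas. Section 2 describes the correspondence and the other ideas we borrow.

### 1.2 Applications and Connections

#### 1.2.1 Unentangled Quantum Proofs

In $\mathsf{QMA}(p)$, a polynomial-time quantum verifier receives $p$ unentangled proofs. The subclass $\mathsf{QMA}_{\mathrm{LOCC}}(p)$, considered by Aaronson, Beigi, Drucker, Fefferman, and Shor [ABDFS09], requires the verifier's measurement to be LOCC across the proofs. We allow any inverse-polynomial gap between completeness and soundness.

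This class lies between two known results. With one-way LOCC it collapses to $\mathsf{QMA}$ [BCY11, BH13, LS15]. If the accepting operator is only required to be separable, it has the full power of $\mathsf{QMA}(2)$ [HM13]. We settle the case in between.

**Theorem 1.5.** *For every polynomially bounded $p$, $\mathsf{QMA}_{\mathrm{LOCC}}(p)=\mathsf{QMA}$.*

Thus any advantage of $\mathsf{QMA}(2)$ over $\mathsf{QMA}$ needs a measurement that is not LOCC across the proofs.

#### 1.2.2 Algorithms for Separability

Let $h_{\mathrm{Sep}}(M)=\max_{\sigma\in\mathrm{Sep}}\mathrm{tr}(M\sigma)$. The quasi-polynomial-time algorithms known in the one-way setting [BCY11, LS15] now have two-way counterparts.

**Theorem 1.6.** *The following tasks can be solved in time $\exp(O(p^4\ln^3(d)/\varepsilon^4))$, up to a factor polynomial in the input length:*

1. *given the accepting operator $M$ of an LOCC protocol, estimate $h_{\mathrm{Sep}}(M)$ to within $\varepsilon$;*
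2. *given a state $\rho$, distinguish $\rho\in\mathrm{Sep}$ from $\mathrm{dist}(\rho,\mathrm{Sep})\ge\varepsilon$.*

The first algorithm needs only the matrix $M$, and not a protocol implementing it.

#### 1.2.3 Quantum Fingerprinting

In the simultaneous message model, Alice and Bob share neither randomness nor entanglement, and each sends one message to a referee. Equality of $n$-bit strings can be decided with $O(\log n)$ qubits, using a swap test [BCWW01].

Hasegawa, Kundu, Le Gall, Nishimura, and Wang [HKLNW25] asked whether such a coherent measurement is necessary. They proved an $\Omega(\sqrt n)$ bound for one-way LOCC referees, and further bounds for restricted two-way referees. We handle all LOCC referees.

**Theorem 1.7.** *Suppose a simultaneous message protocol computes Equality on $n$ bits with error at most $1/3$, each message has at most $q$ qubits, and the referee's measurement is LOCC across the two messages. Then $q=\Omega(n^{1/3})$.*

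#### 1.2.4 Squashed Entanglement

The squashed entanglement [CW04] is $E_{\mathrm{sq}}(\rho_{AB})=\inf\frac12 I(A;B|E)$, where the infimum is over finite-dimensional extensions $\rho_{ABE}$. The main inequality of [BCY11] bounds it below in terms of the one-way distance from $\mathrm{Sep}$. Passing from there to the two-way distance by comparing norms loses a power of $d$. We lose only a power of $\log d$.

**Theorem 1.8.** $E_{\mathrm{sq}}(\rho_{AB})=\Omega\big(\mathrm{dist}(\rho_{AB},\mathrm{Sep})^{14}/\ln^6 d\big)$.

**Paper Organization.** Section 2 outlines the argument and Section 3 collects the facts we use. Section 4 bounds the distinguishing advantage of a protocol by the drift of a martingale. Section 5 bounds that drift and proves Theorems 1.2 and 1.3. Section 6 proves Theorems 1.4 and 1.8, and Section 7 discusses what remains open. Theorems 1.5–1.7 are proved in the appendices.

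## 2 Proof Overview

Consider two parties, Alice and Bob, and fix a protocol. We want to write $\rho_{AB}$ as a mixture of states, each of which the protocol confuses with the product of its own marginals. There are three components.

- First, the advantage of the protocol is bounded by how far the messages move the *listener's* center of mass, summed over all rounds.
- Second, each move is split into two parts using a reference register $E$. Both parts telescope along the protocol tree.
- Last, a cleanup performed before the protocol starts makes both telescoped sums small.

**A Martingale Perspective.** In [GSTW23], a node of the protocol determines a rectangle, and each side of the rectangle has a center of mass. Here a node determines a conditional state, and we take its marginals as the centers of mass.

When Alice sends a message $W$, Bob's marginal makes a martingale step. Measured in relative entropy, the expected size of that step is the mutual information $I(W;B)$ at the node. In a product state all these steps vanish. We show that their sum, the *drift*, bounds the relative entropy between the true transcript and the transcript on $\rho_A\otimes\rho_B$. This is a quantum counterpart of an inequality for classical protocols due to Hadar, Liu, Polyanskiy, and Shayevitz [HLPS19].

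**Why Classical Conditioning Is Not Enough.** The usual way to produce the mixture is to measure spare copies and condition on the outcomes [BRS11, RT12, BH13]. This controls the first message. Later messages come from registers that have already been disturbed, and the spare copies say nothing directly about those.

It would suffice to make $I(A;B)$ small, but that asks too much. If $A$ and $B$ hold the same Haar-random pure state, then $I(A;B)$ is about $\ln 2$, and measuring a few more copies reveals very little about that state.

**A Quantum Reference.** Leave $m$ spare copies *unmeasured*, and call them $E$. The chain rule makes $I(A;B|E)$ as small as $O(\log(d)/m)$. Conditioning on a quantum register does not yield a mixture, so we use $E$ only for accounting. At each node,
$$I(W;B)\le I(W;B|E)+I(W;E).$$

The first term is at most the decrease in $I(A;B|E)$ at that node. This is the computation behind the LOCC monotonicity of squashed entanglement [CW04], with the usually discarded term retained. The second terms add up to $I(\Pi;E)$, where $\Pi$ is the whole transcript. Hence
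$$\text{drift}\ \lesssim\ I(A;B|E)+I(\Pi;E).$$
No intermediate state of the protocol appears on the right.

**Cleanup of the Reference.** It remains to make $I(\Pi;E)$ small. In [GSTW23], a direction that is too elongated gets revealed, and entropy limits how often this can happen. We treat $E$ in the same way.

If the transcript is informative about $E$, we run the entire protocol on a spare pair of registers and reveal its transcript. This lowers the entropy of $E$ by $I(\Pi;E)$. That entropy starts at $O(m\log d)$, so among $L$ such runs there is one for which $I(\Pi;E)=O(m\log(d)/L)$. Choosing $m\approx\sqrt k$ and $L\approx k/2$ gives drift $O(\log(d)/\sqrt k)$.

## 3 Preliminaries

**Notation.** All registers are finite-dimensional, and entropies are in nats. We write $S$ for von Neumann entropy, $D(\cdot\|\cdot)$ for relative entropy, and $I(\cdot\,;\cdot|\cdot)$ for conditional mutual information. The tuple of all parties' registers other than $A_i$ is denoted $A_{-i}$.

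**Protocols.** An LOCC protocol is a finite rooted tree. Each internal node $v$ has a speaker $s(v)\in[p]$ and one completely positive map for each child. These maps act on the speaker's register, have a common output space, and sum to a trace-preserving map. The outcome selects the child and is known to all parties. Registers may grow, so ancillas and unannounced outcomes are covered. The transcript $\Pi$ is the leaf that is reached.

Labeling the leaves "accept" or "reject" defines an accepting operator $M$. Let $\mathcal M$ be the closure of the set of all these operators. It is compact, and it is convex because a party can announce a random choice of protocol. We have
$$\mathrm{dist}(\rho,\sigma)=\max_{M\in\mathcal M}\mathrm{tr}\,M(\rho-\sigma)\le\tfrac12\|\rho-\sigma\|_1.\tag{3.1}$$
In particular, our bounds also hold for limits of finite protocols.

**Useful Inequalities.** The following facts are standard (see [Wil17]). Relative entropy does not increase under channels. For distributions $P,Q$ and states $\rho^w,\sigma^w$,
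$$D\Big(\sum_w P(w)|w\rangle\langle w|\otimes\rho^w\,\Big\|\sum_w Q(w)|w\rangle\langle w|\otimes\sigma^w\Big)=D(P\|Q)+\sum_wP(w)D(\rho^w\|\sigma^w).\tag{3.2}$$
If $\bar\rho=\sum_wP(w)\rho^w$, then for every state $\sigma$,
$$\sum_wP(w)D(\rho^w\|\sigma)=D(\bar\rho\|\sigma)+\sum_wP(w)D(\rho^w\|\bar\rho).\tag{3.3}$$
The last sum is the mutual information between the label $w$ and the register.

The quantity $I(A;B|E)$ is nonnegative, obeys the chain rule, does not increase under a channel on $A$ or on $B$, and is at most $2\ln\dim A$. Conditioning on a classical register averages over its values. For classical $W$ we have $I(W;E)\le S(E)$. Pinsker's inequality gives $\mathrm{TV}(P,Q)\le\sqrt{D(P\|Q)/2}$.

Only Section 6 needs the recovery theorem of Fawzi and Renner. We state it in trace distance, which follows from their fidelity bound by the Fuchs–van de Graaf inequality.

**Theorem 3.1** ([FR15]). *For every state $\rho_{ABE}$ there is a channel $\mathcal R$ from $E$ to $BE$ such that*
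$$\tfrac12\|\rho_{ABE}-\mathcal R(\rho_{AE})\|_1\le\sqrt{I(A;B|E)}.$$

## 4 Distinguishing Advantage via Martingales

Fix a protocol $\mathcal P$ and a state $\rho$ on $A_1\cdots A_p$ with marginals $\rho_1,\dots,\rho_p$. Let $P(v)$ be the probability of reaching node $v$, and let $\rho^v$ be the state conditioned on reaching it. We ignore nodes with $P(v)=0$.

We call the marginal $\rho^v_i$ the *center of mass* of party $i$ at $v$. If $i$ is not the speaker at $v$, then
$$\rho_i^v=\sum_{w}P(w|v)\,\rho_i^w,\tag{4.1}$$
where $w$ ranges over the children of $v$. Thus a listener's center of mass makes a martingale step. Define the size of this step and the total drift by
$$\delta_i(v)=\sum_wP(w|v)\,D(\rho_i^w\|\rho_i^v),\qquad \mathrm{Drift}(\mathcal P,\rho)=\sum_{v\text{ internal}}P(v)\sum_{i\ne s(v)}\delta_i(v).$$
The drift plays the role that expected quadratic variation plays in [GSTW23].

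**Proposition 4.1.** $D\big(\mathcal P(\rho)\,\|\,\mathcal P(\rho_1\otimes\cdots\otimes\rho_p)\big)\le\mathrm{Drift}(\mathcal P,\rho)$.

*Proof.* Run $\mathcal P$ on $\rho_1\otimes\cdots\otimes\rho_p$, and let $Q(v)$ be the probability of reaching $v$. The conditional state at $v$ is a product $\sigma^v_1\otimes\cdots\otimes\sigma_p^v$, and only the speaker's factor changes at each step.

The support of $\rho$ lies in the tensor product of the supports of its marginals. Hence $\rho\preceq C\bigotimes_i\rho_i$ for some finite $C$, and therefore $P(v)\rho^v\preceq C\,Q(v)\bigotimes_i\sigma_i^v$ at every node. It follows that all relative entropies below are finite.

Define the potential
$$\Phi(v)=\sum_{i=1}^pD(\rho_i^v\|\sigma_i^v).$$
It is nonnegative and vanishes at the root. Fix an internal node $v$ with speaker $s$.

The speaker's measurement, with its outcome recorded, is a channel. By data processing and (3.2),
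$$D\big(P(\cdot|v)\,\|\,Q(\cdot|v)\big)+\sum_wP(w|v)\,D(\rho_s^w\|\sigma_s^w)\le D(\rho_s^v\|\sigma_s^v).$$
For a listener $i$ we have $\sigma_i^w=\sigma_i^v$. By (4.1) and (3.3),
$$\sum_wP(w|v)\,D(\rho_i^w\|\sigma_i^w)=D(\rho_i^v\|\sigma_i^v)+\delta_i(v).$$
Adding these relations over all parties gives
$$D\big(P(\cdot|v)\,\|\,Q(\cdot|v)\big)\le\Phi(v)-\sum_wP(w|v)\Phi(w)+\sum_{i\ne s}\delta_i(v).$$

Multiply by $P(v)$ and sum over internal nodes. By the classical chain rule, the left side becomes the relative entropy between the two transcripts. The potential terms telescope to $-\mathbb E[\Phi(\Pi)]\le0$, and what remains is the drift. ∎

## 5 The de Finetti Bound

### 5.1 The Cleanup

Fix a protocol $\mathcal P$ and a $k$-shareable state $\rho$, together with its symmetric extension. Call $\mathbf A_j=(A_{1,j},\dots,A_{p,j})$ the $j$-th *block*. Let $L,m\ge1$ be integers with $L+m\le k$. We use the blocks as follows.

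1. **Cleanup runs.** Run $\mathcal P$ separately on each of $\mathbf A_1,\dots,\mathbf A_L$, obtaining transcripts $\Pi_1,\dots,\Pi_L$. Write $\Lambda_\ell=(\Pi_1,\dots,\Pi_{\ell-1})$.
2. **Reference registers.** For $0\le j\le m$, let $E_j=\mathbf A_{L+1}\cdots\mathbf A_{L+j}$, where $E_0$ is trivial. These blocks are never measured.

For a value $\lambda$ of $\Lambda_\ell$, let $\rho^\lambda$ be the conditional state of block $\ell$ before it is measured. Let $\pi^\lambda$ be the product of the $p$ marginals of $\rho^\lambda$.

Measuring other blocks does not change the average state of block $\ell$, so
$$\mathbb E_\lambda[\rho^\lambda]=\rho.\tag{5.1}$$
Also, conditioned on $\Lambda_\ell=\lambda$, the state of blocks $\ell,\dots,k$ remains invariant under permuting any one party's registers. Indeed, these permutations commute with the measurements on the earlier blocks.

### 5.2 Bounding the Expected Drift

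Two lemmas bound the drift. The first holds for an arbitrary state and an arbitrary reference register.

**Lemma 5.1** (Step Sizes). *Let $\xi$ be a state on $A_1\cdots A_pE$, and let $\Pi$ be the transcript of $\mathcal P$ run on $A_1\cdots A_p$. Then*
$$\mathrm{Drift}(\mathcal P,\xi_{A_1\cdots A_p})\le\sum_{i=1}^pI(A_i;A_{-i}|E)_\xi+(p-1)\,I(\Pi;E).$$

The second shows that the cleanup makes both terms small on average. In its first item, block $\ell$ has not yet been measured.

**Lemma 5.2** (Cleanup). *In the setting of Section 5.1:*

1. *for all $\ell\in[L]$ and $i\in[p]$,* $\ \sum_{j=0}^{m-1}I(A_{i,\ell};A_{-i,\ell}\,|\,E_j\Lambda_\ell)\le2\ln d$;
2. *for all $j\le m$,* $\ \sum_{\ell=1}^LI(\Pi_\ell;E_j\,|\,\Lambda_\ell)\le pm\ln d$.

We prove the lemmas in Sections 5.3 and 5.4, after deriving the main theorems from them.

**Proposition 5.3.** *Suppose $k\ge4p$. For every protocol $\mathcal P$ there is an $\ell\le k$ such that*
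$$\mathbb E_{\lambda\sim\Lambda_\ell}\ \mathrm{TV}\big(\mathcal P(\rho^\lambda),\mathcal P(\pi^\lambda)\big)\le\left(\frac{9p^3\ln^2d}{k}\right)^{1/4}.$$

*Proof.* Take $L=\lceil k/2\rceil$ and $m=\lceil\sqrt{k/p}\,\rceil$. Since $k\ge4p\ge8$, we have $m\le2\sqrt{k/p}\le\sqrt{2k}\le k/2$. Hence $L+m\le k$.

Fix $\ell\in[L]$, an index $j\in\{0,\dots,m-1\}$, and a value $\lambda$ of $\Lambda_\ell$. Apply Proposition 4.1 to $\rho^\lambda$, and Lemma 5.1 to the conditional state of $\mathbf A_\ell E_j$. Averaging over $\lambda$ gives
$$\mathbb E_\lambda\,D\big(\mathcal P(\rho^\lambda)\|\mathcal P(\pi^\lambda)\big)\le\sum_{i=1}^pI(A_{i,\ell};A_{-i,\ell}|E_j\Lambda_\ell)+(p-1)\,I(\Pi_\ell;E_j|\Lambda_\ell).$$

Now average over $\ell$ and $j$. By Lemma 5.2, the average of the right side is at most
$$\frac{2p\ln d}{m}+\frac{p(p-1)m\ln d}{L}\le\frac{2p^{3/2}\ln d}{\sqrt k}+\frac{4p^{3/2}\ln d}{\sqrt k}.$$
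So for some $\ell$, the left side is at most $6p^{3/2}\ln(d)/\sqrt k$. Pinsker's inequality and concavity of the square root complete the proof. ∎

*Proof of Theorem 1.2.* Let $\varepsilon$ be the claimed bound. If $k<4p$, then $\varepsilon>1$ and there is nothing to prove.

Otherwise, fix a protocol with accepting operator $M$ and take $\ell$ from Proposition 5.3. The state $\sigma=\mathbb E_\lambda[\pi^\lambda]$ is separable, and (5.1) gives $\mathrm{tr}\,M(\rho-\sigma)\le\varepsilon$. By continuity,
$$\max_{M\in\mathcal M}\ \min_{\sigma\in\mathrm{Sep}}\ \mathrm{tr}\,M(\rho-\sigma)\le\varepsilon .$$
Both sets are compact and convex, and the objective is affine in each argument. The minimax theorem therefore gives a single $\sigma$ that works for every $M$. By (3.1), $\mathrm{dist}(\rho,\sigma)\le\varepsilon$. ∎

*Proof of Theorem 1.3.* Give each party $k=\lfloor N/p\rfloor\ge N/(2p)$ of the registers. This shows that $\rho$ is $k$-shareable. After the cleanup runs, all unmeasured registers are still exchangeable, including those held by different parties. Hence each $\pi^\lambda$ has the form $\tau^{\otimes p}$.

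Now repeat the preceding proof, with the convex hull of the states $\tau^{\otimes p}$ in place of $\mathrm{Sep}$. This set is also compact. ∎

### 5.3 Bounds on Step Sizes (Proof of Lemma 5.1)

Let $\xi^v$ be the state of $A_1\cdots A_pE$ conditioned on reaching $v$, and set
$$J_i(v)=I(A_i;A_{-i}|E)_{\xi^v}.$$
For an internal node $v$, let $W$ be a classical register recording the next message. A subscript $v$ on an information quantity refers to the state just after that message,
$$\sum_wP(w|v)\,|w\rangle\langle w|_W\otimes\xi^w .$$
For a listener $i$, data processing and the chain rule give
$$\delta_i(v)=I(W;A_i)_v\le I(W;A_iE)_v=I(W;A_i|E)_v+I(W;E)_v.\tag{5.2}$$
We sum the two terms on the right separately.

**The Conditional Term.** Fix a party $i$. If $i$ listens at $v$, the speaker applies a channel to $A_{-i}$. Therefore
$$J_i(v)\ge I(A_i;WA_{-i}|E)_v=I(A_i;W|E)_v+\sum_wP(w|v)J_i(w).$$
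If $i$ speaks at $v$, the channel acts on $A_i$, and
$$J_i(v)\ge I(WA_i;A_{-i}|E)_v\ge I(A_i;A_{-i}|EW)_v=\sum_wP(w|v)J_i(w).$$
Multiply by $P(v)$ and sum over internal nodes. Since $J_i\ge0$ at the leaves,
$$\sum_{v:\,s(v)\ne i}P(v)\,I(W;A_i|E)_v\le I(A_i;A_{-i}|E)_\xi.\tag{5.3}$$

**The Reference Term.** No party acts on $E$, so $\xi_E^v=\sum_wP(w|v)\xi_E^w$ at every internal node. Hence
$$I(W;E)_v=S(\xi_E^v)-\sum_wP(w|v)S(\xi_E^w).$$
These differences telescope:
$$\sum_{v\text{ internal}}P(v)\,I(W;E)_v=S(\xi_E)-\mathbb E\big[S(\xi_E^\Pi)\big]=I(\Pi;E).\tag{5.4}$$

**Final Bound.** Multiply (5.2) by $P(v)$, and sum over the internal nodes and over the $p-1$ listeners at each node. Equations (5.3) and (5.4) give the lemma. ∎

### 5.4 Cost of the Cleanup (Proof of Lemma 5.2)

For the first item, fix $j<m$. For every party other than $i$, exchange its registers in blocks $\ell$ and $L+j+1$. This preserves the state conditioned on $\Lambda_\ell$, and it does not touch $A_{i,\ell}$ or $E_j$. Therefore
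$$I(A_{i,\ell};A_{-i,\ell}|E_j\Lambda_\ell)=I(A_{i,\ell};A_{-i,L+j+1}|E_j\Lambda_\ell)\le I(A_{i,\ell};\mathbf A_{L+j+1}|E_j\Lambda_\ell).$$
Since $E_{j+1}=E_j\mathbf A_{L+j+1}$, the chain rule sums the right side over $j$ to
$$I(A_{i,\ell};E_m|\Lambda_\ell)\le2\ln d.$$

For the second item, consider the state after all $L$ runs. Later runs do not affect the joint state of the earlier transcripts and $E_j$. The transcripts are classical, so
$$\sum_{\ell=1}^LI(\Pi_\ell;E_j|\Lambda_\ell)=I(\Pi_1\cdots\Pi_L;E_j)\le S(E_j)\le pm\ln d .\qquad∎$$

## 6 Reductions for One-Sided Extensions

The cleanup runs consume copies of both registers. When only $B$ has copies, we manufacture approximate copies of $A$ from them.

*Proof of Theorem 1.4.* Let $m=\lfloor K^{1/3}\rfloor$ and $k=m^2$. By the chain rule,
$$\sum_{j=0}^{m-1}I(A;B_{j+1}|B_1\cdots B_j)\le2\ln d .$$
Fix $j<m$ whose term is at most $2\ln(d)/m$, and write $F=B_1\cdots B_j$. Apply Theorem 3.1 to recover $A$ from $F$, and then discard $F$. This gives a channel $\mathcal S$ from $F$ to $A$ such that $\tilde\rho=\mathcal S(\rho_{FB_{j+1}})$ satisfies
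$$\tfrac12\|\rho_{AB}-\tilde\rho\|_1\le\sqrt{2\ln(d)/m}.$$

We claim that $\tilde\rho$ is $k$-shareable. Among $B_1,\dots,B_K$, choose $k$ disjoint groups of $j$ registers and $k$ further single registers. This is possible because $k(j+1)\le m^3\le K$. Apply $\mathcal S$ to each group, and discard the original $A$ and the unused registers.

The result has $k$ registers of each type. It is invariant under permuting either type, because the $B_j$ were exchangeable. Every pair consisting of one register of each type is in the state $\tilde\rho$. This proves the claim.

Theorem 1.2 with $p=2$ now gives $\mathrm{dist}(\tilde\rho,\mathrm{Sep})\le3\sqrt{\ln(d)/m}$. By (3.1) and $m\ge K^{1/3}/2$,
$$\mathrm{dist}(\rho_{AB},\mathrm{Sep})\le(3+\sqrt2)\sqrt{\ln(d)/m}\le7\sqrt{\ln d}\,/K^{1/6}.\qquad∎$$

The next proof uses the repeated-recovery argument of Li and Winter [LW18].

*Proof of Theorem 1.8.* Let $\varepsilon=\mathrm{dist}(\rho_{AB},\mathrm{Sep})$, which we may assume is positive. Take any extension $\rho_{ABE}$, put $\eta=\sqrt{I(A;B|E)}$, and let $\mathcal R$ be the channel from Theorem 3.1. Starting from $\rho_{AE}$, apply $\mathcal R$ to $E$ a total of $K$ times, producing $B_1,\dots,B_K$.

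By induction, after the $j$-th application the state of $AB_jE$ is within trace distance $j\eta$ of $\rho_{ABE}$. Later applications do not change the marginal on $AB_j$. Randomly permuting the $B_j$ therefore gives a $K$-extendible state within $K\eta$ of $\rho_{AB}$. By Theorem 1.4,
$$\varepsilon\le K\eta+7\sqrt{\ln d}\,/K^{1/6}.$$
Choose $K=\lceil(14\sqrt{\ln d}/\varepsilon)^6\rceil$. Then $\eta\ge\varepsilon/(2K)$, and so $I(A;B|E)=\Omega(\varepsilon^{14}/\ln^6d)$. ∎

## 7 Directions Towards Further Improvements

### 7.1 The Number of Copies

Logarithmically many copies are necessary even for two parties.

**Example 7.1.** Take $k$ registers for each party. Each register holds $k$ qubits and a label in $[k]$, and each party's labels form an independent uniform permutation. For all $a,b$, qubit $b$ of Alice's register labeled $a$ forms an EPR pair with qubit $a$ of Bob's register labeled $b$. The marginal on one register of each party is $k$-shareable, with $d=k2^k$.

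The parties announce their labels, select the corresponding qubits, and measure both in a common random basis, either $X$ or $Z$. Their outcomes always agree. On a separable state they agree with probability at most $3/4$. The distance from $\mathrm{Sep}$ is thus at least $1/4$, while $k=\Theta(\log d)$.

Our bound is quadratic because we pay twice. The reference needs about $\log d$ copies, and cleaning it takes a number of runs proportional to its entropy, about $\log^2d$. A cleanup using $O(\log d)$ copies would improve Theorem 1.7 to $\Omega(\sqrt n)$, matching the classical upper bound [Amb96]. We also do not know whether the dependence on $d$ can be removed from Theorem 1.8.

### 7.2 Separable Measurements

One can ask for the same theorem when both $M$ and $I-M$ are separable operators. Such a measurement need not come from a protocol tree, and both Proposition 4.1 and Lemma 5.1 rely on the tree. An extension to this case would bring the collapse closer to the characterization of $\mathsf{QMA}(2)$ in [HM13], where only $M$ is required to be separable.

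## References

[ABDFS09] S. Aaronson, S. Beigi, A. Drucker, B. Fefferman, and P. Shor. The power of unentanglement. *Theory of Computing*, 2009.

[Amb96] A. Ambainis. Communication complexity in a 3-computer model. *Algorithmica*, 1996.

[BCWW01] H. Buhrman, R. Cleve, J. Watrous, and R. de Wolf. Quantum fingerprinting. *Physical Review Letters*, 2001.

[BCY11] F. Brandão, M. Christandl, and J. Yard. Faithful squashed entanglement. *Communications in Mathematical Physics*, 2011. Erratum, 2012.

[BH13] F. Brandão and A. Harrow. Quantum de Finetti theorems under local measurements with applications. *STOC*, 2013.

[BRS11] B. Barak, P. Raghavendra, and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. *FOCS*, 2011.

[CKMR07] M. Christandl, R. König, G. Mitchison, and R. Renner. One-and-a-half quantum de Finetti theorems. *Communications in Mathematical Physics*, 2007.

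[CW04] M. Christandl and A. Winter. "Squashed entanglement": an additive entanglement measure. *Journal of Mathematical Physics*, 2004.

[FR15] O. Fawzi and R. Renner. Quantum conditional mutual information and approximate Markov chains. *Communications in Mathematical Physics*, 2015.

[GSTW23] U. Girish, M. Sinha, A. Tal, and K. Wu. Fourier growth of communication protocols for XOR functions. *FOCS*, 2023.

[HKLNW25] A. Hasegawa, S. Kundu, F. Le Gall, H. Nishimura, and Q. Wang. Does there exist a quantum fingerprinting protocol without coherent measurements? Preprint, 2025.

[HLPS19] U. Hadar, J. Liu, Y. Polyanskiy, and O. Shayevitz. Communication complexity of estimating correlations. *STOC*, 2019.

[HM13] A. Harrow and A. Montanaro. Testing product states, quantum Merlin-Arthur games and tensor optimization. *Journal of the ACM*, 2013.

[LS15] K. Li and G. Smith. Quantum de Finetti theorem under fully-one-way adaptive measurements. *Physical Review Letters*, 2015.

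[LW18] K. Li and A. Winter. Squashed entanglement, $k$-extendibility, quantum Markov chains, and recovery maps. *Foundations of Physics*, 2018.

[MW05] C. Marriott and J. Watrous. Quantum Arthur–Merlin games. *Computational Complexity*, 2005.

[RT12] P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. *SODA*, 2012.

[Wil17] M. Wilde. *Quantum Information Theory*, 2nd edition. Cambridge University Press, 2017.

## A Proof Systems and Algorithms

Let $\mathcal T$ be the channel on $(A_{i,j})_{i\in[p],j\in[k]}$ that keeps one uniformly random register of each party, chosen independently, and discards the rest. It has two properties:

- For every input $\omega$, the state $\mathcal T(\omega)$ is $k$-shareable. An extension is obtained by randomly permuting each party's registers in $\omega$.
- Every separable state is an output of $\mathcal T$, since $\mathcal T(\bigotimes_i\tau_i^{\otimes k})=\bigotimes_i\tau_i$.

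Therefore, if $k\ge9p^3\ln^2(d)/\gamma^4$, Theorem 1.2 shows that every $M\in\mathcal M$ satisfies
$$h_{\mathrm{Sep}}(M)\le\max_\omega\ \mathrm{tr}\big(M\,\mathcal T(\omega)\big)\le h_{\mathrm{Sep}}(M)+\gamma.\tag{A.1}$$

*Proof of Theorem 1.5.* A verifier may ignore all but one proof, so $\mathsf{QMA}\subseteq\mathsf{QMA}_{\mathrm{LOCC}}(p)$.

Conversely, consider a verifier with $p$ proofs of $q$ qubits each, completeness $c$, soundness $s$, and accepting operator $M\in\mathcal M$. Put $\gamma=(c-s)/2$. Let $k$ be the smallest power of two that is at least $9p^3q^2/\gamma^4$, which is polynomially bounded.

The new verifier receives one proof of $pkq$ qubits, applies $\mathcal T$, and runs the original verifier. By (A.1), it has completeness $c$ and soundness at most $s+\gamma$. The gap is inverse-polynomial, so standard $\mathsf{QMA}$ amplification applies [MW05]. ∎

*Proof of Theorem 1.6.* Take $\gamma=\varepsilon/2$ and $k=\lceil9p^3\ln^2(d)/\gamma^4\rceil$. The input space of $\mathcal T$ has dimension at most $d^{pk}=\exp(O(p^4\ln^3(d)/\varepsilon^4))$.

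For the first task, the middle term of (A.1) is the largest eigenvalue of $\mathcal T^*(M)$. We compute it to within $\varepsilon/2$.

For the second task, consider $\min_\omega\frac12\|\rho-\mathcal T(\omega)\|_1$. It is zero when $\rho$ is separable. When $\mathrm{dist}(\rho,\mathrm{Sep})\ge\varepsilon$, it is at least $\varepsilon/2$, by Theorem 1.2 and (3.1). This is the minimum of a convex Lipschitz function over density matrices. It can be approximated to within $\varepsilon/8$ in time polynomial in the dimension and $1/\varepsilon$. ∎

## B Equality Lower Bound

*Proof of Theorem 1.7.* Let $\alpha_x$ and $\beta_y$ be the messages on inputs $x$ and $y$. They may be mixed states, which accounts for private randomness. Let $\mathcal P$ be the referee's protocol, and assume $q\ge1$.

Choose $k=O(q^2)$ with $k\ge8$ so that the bound in Proposition 5.3, for $p=2$ and $d=2^q$, is at most $1/6$. Let $X$ be uniform on $\{0,1\}^n$. Apply the proposition to the extension
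$$\mathbb E_X\big[\alpha_X^{\otimes k}\otimes\beta_X^{\otimes k}\big],$$
and let $\Lambda=\Lambda_\ell$ be the resulting cleanup transcripts.

Draw $X'$ from the conditional distribution of $X$ given $\Lambda$, independently of $X$ given $\Lambda$. The blocks are independent given $X$, so
$$\rho^\lambda=\mathbb E[\alpha_X\otimes\beta_X\mid\Lambda=\lambda],\qquad \pi^\lambda=\mathbb E[\alpha_X\otimes\beta_{X'}\mid\Lambda=\lambda].$$

The referee accepts each $\rho^\lambda$ with probability at least $2/3$. On average, it therefore accepts $\pi^\lambda$ with probability at least $1/2$. By soundness, this average is at most $\frac13+\frac23\Pr[X'=X]$. Hence
$$\Pr[X'=X]\ge\tfrac14 .$$

On the other hand, $X'$ is the outcome of a measurement $\{F_x\}$ on at most $2qk$ qubits, whose state $\xi_X$ depends only on $X$. Since $\xi_x\preceq I$,
$$\Pr[X'=X]=2^{-n}\sum_x\mathrm{tr}(F_x\xi_x)\le2^{-n}\sum_x\mathrm{tr}(F_x)\le2^{2qk-n}.$$
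Thus $2qk\ge n-2$. As $k=O(q^2)$, we conclude that $q=\Omega(n^{1/3})$. ∎
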